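\documentclass[reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\bp}{\mathbf p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Minimal excision and Steklov eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

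\begin{document}

\begin{abstract}
Let $M$ be a closed minimal submanifold, of dimension at least two, of the boundary of a Riemannian manifold $X$. Assume that the second fundamental form of $\partial X$ has positive trace along $M$ and that the Jacobi fields of $M$ come from isometries of $X$. We prove that, for every large $N$, one can remove $N$ small balls from $M$ and deform what remains into an embedded free boundary minimal submanifold of $X$. These submanifolds converge to $M$, and their Steklov spectra converge to a weighted Laplace spectrum of $M$. Under the two hypotheses above, this answers a question of Karpukhin and Stern in all dimensions and codimensions. In particular, every closed strictly mean convex boundary is a limit of free boundary minimal hypersurfaces. In the unit ball of any dimension at least three, we obtain such hypersurfaces with any large number of boundary components and with first Steklov eigenvalue equal to one.
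\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a compact connected Riemannian manifold of dimension $m\geq2$ with nonempty boundary. Its Steklov eigenvalues
\[0=\sigma_0(\Omega)<\sigma_1(\Omega)\leq\sigma_2(\Omega)\leq\cdots\]
are the numbers $\sigma$ for which some nonzero harmonic function satisfies $\partial_nf=\sigma f$ on $\partial\Omega$. Excision from a closed manifold $M$ is an effective way of testing how large they can be. For $m\geq3$, Brisson \cite{Bri} showed that removing a thin tube around a submanifold makes $\sigma_1(\Omega)|\partial\Omega|^{1/(m-1)}$ arbitrarily large, while the normalized eigenvalues
\[\bar\sigma_j(\Omega)=\sigma_j(\Omega)\,|\partial\Omega|\,|\Omega|^{\frac{2-m}{m}}\]
tend to zero. Girouard and Lagac\'e \cite{GL} removed many small balls instead, and obtained $\bar\sigma_j\to\lambda_j(M)|M|^{2/m}$, where $\lambda_j$ are the Laplace eigenvalues.

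The metrics that one would most like to find are the extremal ones, that is, the critical points of $\bar\sigma_j$. By work of Fraser and Schoen \cite{FS} and of Karpukhin and M\'etras \cite{KM}, they correspond to free boundary minimal submanifolds of Euclidean balls, just as extremal metrics for the Laplacian correspond to minimal submanifolds of spheres. In this paper we start from a closed minimal submanifold. We show that the holes can be placed, and the metric corrected, so that the perforated manifold is exactly extremal. The construction uses no symmetry and works in a general ambient manifold.

\subsection{Minimal excision of closed submanifolds}

Let $(X,g)$ be a smooth Riemannian manifold with boundary, and let $t$ be the distance to $\partial X$. A compact embedded submanifold $\Sigma\subset X$ is a \emph{free boundary minimal submanifold} if it is minimal, satisfies $\Sigma\cap\partial X=\partial\Sigma$, and meets $\partial X$ orthogonally.

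Let $M$ be a closed connected embedded minimal submanifold of $\partial X$, of dimension $m$. We allow $M$ to be a whole component of $\partial X$. The function
\[H=-\dv_M\partial_t\]
is the trace over $TM$ of the second fundamental form of $\partial X$. It equals $m$ when $X$ is a unit ball. We say that $M$ is \emph{nondegenerate up to isometries} if each Jacobi field of $M\subset\partial X$ is the normal part of a Killing field of $X$ tangent to $\partial X$. When $H>0$, we denote by $0=\lambda_0(M,H)<\lambda_1(M,H)\leq\cdots$ the eigenvalues of $-\Delta f=\lambda Hf$. Throughout, $\omega=|\s^{m-1}|$.

\begin{theorem}\label{thm:main}
Suppose that $m\geq2$, that $H>0$ and that $M$ is nondegenerate up to isometries. For every sufficiently large integer $N$ there is a smooth free boundary minimal submanifold $\Sigma_N\subset X$ which is diffeomorphic to $M$ with $N$ disjoint balls removed. As $N\to\infty$, the following hold.
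\begin{enumerate}
\item $\Sigma_N$ converges to $M$ in Hausdorff distance and as a varifold. The measure of $\partial\Sigma_N$ converges weakly to $H\,dv_M$.
\item The boundary components are at mutual distance at least $C^{-1}N^{-1/m}$. Around each of them, $\Sigma_N$ dilated by $1/\tau$ converges to a half-catenoid of waist $1$, where
\begin{equation}\label{eq:tau}
N\omega\tau^{m-1}=\int_MH\,dv_M.
\end{equation}
\item For each $j$, we have $\sigma_j(\Sigma_N)\to\lambda_j(M,H)$.
\end{enumerate}
\end{theorem}

A component of $\partial X$ has no normal directions in $\partial X$, so it is automatically minimal and nondegenerate.

\begin{corollary}\label{cor:hyper}
If $\dim X\geq3$, every closed component of $\partial X$ with positive mean curvature is the limit of smooth embedded free boundary minimal hypersurfaces $\Sigma_N\subset X$ with $N$ boundary components. This applies to every bounded strictly mean convex domain of $\R^{m+1}$, $m\geq2$.
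\end{corollary}

\begin{remark}
The first variation formula shows that a varifold limit $M\subset\partial X$ of free boundary minimal submanifolds must be minimal in $\partial X$ and satisfy $H\geq0$; see \eqref{eq:bdrymeasure}. Nondegeneracy cannot simply be dropped, by Example~\ref{ex}. We do not treat the case where $H$ has zeros.
\end{remark}

\subsection{Application to extremal metrics}

On a free boundary minimal submanifold of the unit ball $\B^d$, the coordinates are Steklov eigenfunctions with eigenvalue $1$. The induced metric is extremal for $\bar\sigma_1$ when this is the first nonzero eigenvalue \cite{KM}.

\begin{theorem}\label{thm:ball}
Let $X=\B^d$, and let $M\subset\s^{d-1}$ be as in Theorem~\ref{thm:main}. Suppose that the $d$ coordinates form a basis of the eigenspace of $\lambda_1(M)$. Then, for large $N$,
\[\sigma_1(\Sigma_N)=\cdots=\sigma_d(\Sigma_N)=1<\sigma_{d+1}(\Sigma_N),\]
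and $\bar\sigma_1(\Sigma_N)\to\lambda_1(M)|M|^{2/m}$.
\end{theorem}

The hypotheses hold for the minimal Clifford products $\s^{i}\times\s^{m-i}\subset\s^{m+1}$, by separation of variables. They also hold for the sphere itself.

\begin{corollary}
For every $m\geq2$ and every large $N$, the sphere $\s^m$ with $N$ balls removed embeds in $\B^{m+1}$ as a free boundary minimal hypersurface with $\sigma_1=1$.
\end{corollary}

These hypersurfaces therefore satisfy the conjecture of Fraser and Li \cite{FL} that embeddedness forces $\sigma_1=1$. We do not claim that they maximize $\bar\sigma_1$.

\subsection{Discussion and existing literature}

Karpukhin and Stern \cite{KS} found that the free boundary minimal surfaces which maximize $\bar\sigma_1$ converge to a closed minimal surface in the boundary sphere as the number of boundary components grows. They asked \cite[Open Question 7]{KS} whether every minimal submanifold of the boundary of a smooth convex domain is such a limit, and in particular whether the boundary itself is one. Theorem~\ref{thm:main} and Corollary~\ref{cor:hyper} answer the two parts of this question under the stated hypotheses.

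To our knowledge, the earlier positive results concern surfaces in round balls. They come from eigenvalue optimization \cite{FS,KS,KKMS} or, in $\B^3$, from a symmetric gluing construction of Kapouleas and Zou \cite{KZ1}. In higher-dimensional balls, examples of known topology have been obtained by reduction to ordinary differential equations \cite{FGM,SW}. Min-max theory gives infinitely many free boundary minimal hypersurfaces in ambient dimensions $3$ to $7$ \cite{Wang}, without prescribing their topology.

The use of many small catenoids goes back to the doubling constructions of Kapouleas \cite{Kap}; see \cite{KZ2} for hypersurfaces of $\s^4$ and \cite{FP} for gluing with higher-dimensional catenoids. The work closest to ours in method is that of Chu and Stern \cite{CS}. They place the necks of a doubling at a minimizer of a Coulomb-type energy. They need this minimizer to be quantitatively nondegenerate, and achieve this for generic metrics on three-manifolds. We extremize the exact reduced area rather than its leading term, so no nondegeneracy of the configuration is needed. To control the extremal configuration, we adapt an argument of Lieb for Coulomb gases, in which one charge is moved at a time; see \cite{PS}. Part (3) of Theorem~\ref{thm:main} is a homogenization statement in the spirit of \cite{GL}.

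\subsection{Plan of the paper}

In Section~\ref{sec:graphs} we expand the area of graphs over $M$. In Section~\ref{sec:necks} we compute the cost of replacing a small disc by a half-catenoid. In suitable variables, the total area is then a perturbation of the energy of $N$ charges with a screened Coulomb interaction. In Section~\ref{sec:holes} we extend this energy to all configurations, including those where the holes collide, and show that the extension plays no role near the maximum of the reduced energy. The theorems are proved in Section~\ref{sec:main}.

\section{Graphs in Fermi coordinates}\label{sec:graphs}

Let $E$ be the normal bundle of $M$ in $\partial X$, of rank $k\geq0$, and let $J=\nabla^*\nabla-\mathcal B$ be the Jacobi operator. The normal exponential maps of $M\subset\partial X$ and of $\partial X\subset X$ give coordinates $(x,v,t)$, with $x\in M$ and $v\in E_x$, in which $g=dt^2+g_t$. The graph $t=u(x)$, $v=v(x)$ has area $\int_MA\,dv_M$, where $A$ is a smooth function of $x$, $u$ and $y=(v,du,\nabla v)$ which is even in $du$. Since $M$ is minimal in $\partial X$,
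\begin{equation}\label{eq:A}
A=1-Hu+\tfrac12\big(|du|^2+|\nabla v|^2-\langle\mathcal Bv,v\rangle\big)+O\big(u^2+|u||y|+|y|^3\big).
\end{equation}

The half-catenoid of waist $a$ is the hypersurface $t=c_a(|x|)$ of $\R^m\times[0,\infty)$, where
\[c(r)=\int_1^r\frac{ds}{\sqrt{s^{2m-2}-1}},\qquad c_a(r)=a\,c(r/a).\]
Its vertical flux is $\omega a^{m-1}$. The function $c$ is bounded if $m\geq3$, and $c(r)\sim\log r$ if $m=2$.

Fix a small number $\delta>0$, to be chosen in \eqref{eq:delta}. With $\tau$ as in \eqref{eq:tau}, set
\[\eps=\delta N^{-1/m},\quad R=\frac\eps\tau,\quad\theta=\omega R^{2-m},\quad\eta=\tau\theta,\quad h=\tau c(R),\quad\rho=\frac{\eps^2}{\eta}H=\frac{\delta^mH}{\int_MH\,dv_M}.\]
Constants may depend on $X$, $M$ and $\delta$, but not on $N$. As $N\to\infty$ we have $R\to\infty$ and
\begin{equation}\label{eq:scales}
\eps\asymp R^{1-m}\asymp\theta/R,\qquad\tau\asymp R^{-m},\qquad\eta\asymp\eps^2.
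\end{equation}
We write $\tO(\kappa)$ for a quantity bounded by $C\kappa(\log R)^C$. \emph{Unless stated otherwise, $M$ now carries the metric $\eps^{-2}g$, and areas of submanifolds of $X$ are measured in the unit $\eta^2\eps^{m-2}$.} Thus $M$ has volume comparable to $N$ and diameter comparable to $1/\eps$, and $\int_M\rho=N$.

Define $a(z)$, close to $1$, and $\Psi(z)$ by
\[c_{a(z)}(R)=c(R)+\theta z,\qquad\Psi'(z)=a(z)^{m-1},\qquad\Psi(0)=0,\]
and put $\mu=\Psi''(0)$ and $L=|\log\mu|^2$. The function $a\mapsto c_a(R)/c(R)$ converges smoothly to the identity. It follows that
\[\mu\asymp\frac\eta h\asymp\begin{cases}R^{2-m}&\text{if }m\geq3,\\1/\log R&\text{if }m=2,\end{cases}\qquad\qquad\frac{\eps}{\sqrt\mu}=\tO(1/R).\]
It also follows that $\Psi(z)=\mu^{-1}\widehat\Psi(\mu z)$, where $\widehat\Psi(s)=s+s^2/2+O(s^3)$ has uniformly bounded derivatives on a fixed neighbourhood of $0$.

For a function $w$ and a section $V$ of $E$, we write
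\[Dw=(\sqrt\mu\,w,dw),\qquad DV=(\eps V,\nabla V),\qquad D(w,V)=(Dw,DV).\]

\begin{lemma}\label{lem:graph}
Let $u=h+\eta z$, $v=\eta V$ and $w=\Psi(z)$. Up to an additive constant, the area of the graph is $\int_M\mathcal L$, where
\begin{align*}
\mathcal L&=\tfrac12|dz|^2-\rho z+\tfrac12\big(|\nabla V|^2-\eps^2\langle\mathcal BV,V\rangle\big)+e_1\\
&=\tfrac12\big(|dw|^2+\mu\rho w^2\big)-\rho w+\tfrac12\big(|\nabla V|^2-\eps^2\langle\mathcal BV,V\rangle\big)+e_0+e_1.
\end{align*}
Here $e_0$ is a function of $(x,Dw)$, and $e_1$ is a function of $(x,Dz,DV)$ or, equivalently, of $(x,Dw,DV)$. Where $Dw$ and $DV$ are $O(L)$, we have $e_0=O(\sqrt\mu L^3)$ and $e_1=\tO(1/R)$, together with their derivatives of each order in these variables.
\end{lemma}

\begin{proof}
Put $q=\eta/\eps\asymp\eps$. The integrand is $q^{-2}A$, evaluated at $u=h+\eta z$ and $y=q(\eps V,dz,\nabla V)$. The explicit terms of \eqref{eq:A} give the first formula. Since $\eta/\sqrt\mu\asymp\sqrt\mu\,h$, we have $u=h(1+o(1))$. The remainder and its derivatives are therefore $\tO(h^2/q^2+h/q+q)=\tO(1/R)$. For the second formula, substitute $z=\mu^{-1}\widehat\Psi^{-1}(\mu w)=w-\mu w^2/2+O(\mu^2|w|^3)$.
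\end{proof}

\section{Mixed problems on half-catenoids}\label{sec:necks}

Fix $p\in M$. Take normal coordinates for $(M,g)$ at $p$ and an orthonormal frame of $E$ which is parallel along rays, and divide $x$, $v$ and $t$ by $\tau$. The metric $\tau^{-2}g$ takes the form $G_p(\tau x,\tau v,\tau t)$, where $G_p$ is smooth and is Euclidean at the origin. The ball $B_1(p)$ becomes $\{r\leq R\}$, with $r=|x|$. The graph of $(z,V)$ becomes $t=c(R)+\theta z$, $v=\theta V$, and our unit of area becomes $\omega\theta$. In this section $u$ and $v$ refer to these dilated coordinates.

\subsection{The linear problem}

Let $\cC$ be the part $r\leq R$ of the half-catenoid of waist $1$. For $a$ near $1$, choose rotation equivariant parametrizations $X_a$, defined on $\cC$, of the half-catenoid of waist $a$. We take them smooth in $a$ and equal to $(x,c_a(r))$ for $r\geq2$. Choose also an equivariant transversal field $Z$ which is horizontal along the waist and equals $\partial_t$ for $r\geq2$. Nearby submanifolds of $\R^{m}\times\R^k\times[0,\infty)$ are parametrized by $X_a+\phi_0Z+\phi'$, where $\phi=(\phi_0,\phi'):\cC\to\R\times\R^k$.

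Let $\mathcal J_a$ and $\mathcal N_a$ be the linearizations, for the Euclidean metric, of the Euler--Lagrange operator of the area and of the free boundary condition. Up to nonvanishing factors, $\mathcal J_a$ is the Jacobi operator acting on the normal component of $\phi_0Z$ and the Laplacian of the catenoid acting on $\phi'$. In both cases $\mathcal N_a$ is the Neumann operator.

Let $\|\phi\|_{\mathcal X}$ be the supremum of the $C^{2,1/2}$ norms of $\phi$ on the dyadic annuli of $\cC$, each dilated to unit size. Let $\|\psi\|_{\mathcal Y}$ be defined in the same way from the $C^{0,1/2}$ norms of $r^2\psi$. Fix a nonzero smooth function $\zeta(r)\geq0$ supported in $(2,3)$.

\begin{lemma}\label{lem:linear}
For $a$ close to $1$ and $R$ large, the problem
\[\begin{cases}
\mathcal J_a\phi=\psi+(\zeta\langle\alpha,x\rangle,0)&\text{in }\cC,\\
\mathcal N_a\phi=\psi_\partial&\text{on the waist},\\
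\phi=0&\text{on }\{r=R\},
\end{cases}\qquad\qquad\int\zeta\phi_0\,x\,dx=0,\]
has a unique solution $(\phi,\alpha)$ with $\alpha\in\R^m$, and
\[\|\phi\|_{\mathcal X}+|\alpha|\leq C(\log R)^2\big(\|\psi\|_{\mathcal Y}+\|\psi_\partial\|_{C^{1,1/2}}\big).\]
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero. By the Schauder estimates it suffices to bound $\sup|\phi|+|\alpha|$.

Consider the radial function on the catenoid with Laplacian $-r^{-2}$, outward derivative $1$ on the waist, and value $0$ at $r=R$. Direct integration shows that it is at most $C(\log R)^2$. The maximum principle then gives the bound for $\phi'$.

For $r\geq3$, the equation for $\phi_0$ is rotation invariant and in divergence form. It has no lower order terms, and its coefficients are $\delta_{ij}+O(r^{-2})$. Radial barriers give
\begin{equation}\label{eq:barrier}
|\phi_0|\leq Cr^{2-m}\sup_{r=3}|\phi_0|+C(\log R)^2\|\psi\|_{\mathcal Y}\qquad(r\geq3).
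\end{equation}
Suppose that the estimate fails along a sequence $R\to\infty$, and normalize $\sup|\phi_0|+|\alpha|=1$. By \eqref{eq:barrier}, a subsequence converges to a nonzero solution $(\phi_0,\alpha)$ on a complete half-catenoid, with $\psi=0$, $\psi_\partial=0$ and $\phi_0=O(r^{2-m})$.

Horizontal translations give Jacobi fields proportional to $r^{-m}x_j$, and these satisfy the Neumann condition. Integrating the equation against them gives $\alpha=0$, because the boundary terms at infinity vanish.

Now separate variables. In degree $0$, the Neumann solutions are multiples of the field generated by dilations. This field is comparable to $c(r)$ at infinity, so it is not $O(r^{2-m})$. In degree $1$ they are the translations, which the integral condition excludes. In degree at least $2$, let $\varphi$ be the radial part of the Neumann solution equal to $1$ on the waist. Put $y=r^{1-m}$ and differentiate with respect to arclength. The Wronskian $r^{m-1}y^2(\varphi/y)'$ vanishes on the waist and increases strictly as long as $\varphi>0$. Hence $(\varphi/y)'\geq C^{-1}r^{m-1}$ for large $r$, and $\varphi$ is unbounded. So $\phi_0=0$, a contradiction.
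\end{proof}

\subsection{Replacing a disc by a neck}

For $f=(f_0,f'):\s^{m-1}\to\R\times\R^k$, denote the mean by $\bar f$ and set
\begin{align*}
\|f\|&=\sqrt\mu\,|\bar f_0|+\eps|\bar f'|+\|f-\bar f\|_{C^{2,1/2}},\\
\|f\|_*&=\mu^{-1/2}|\bar f_0|+\eps^{-1}|\bar f'|+\|f-\bar f\|_{C^{1,1/2}}.
\end{align*}

\begin{definition}
A functional $\cR$ on a ball of the norm $\|\cdot\|$ centred at $0$ is \emph{$\kappa$-small} if $\cR(0)=0$ and $d\cR(f)\dot f=\overline{\langle n(f),\dot f\rangle}$, where the \emph{gradient} $n$ has $C^1$ norm at most $\kappa$ as a map from $\|\cdot\|$ to $\|\cdot\|_*$.
\end{definition}

\begin{proposition}\label{prop:neck}
Let $N$ be large, and let $f=(z,V)$ be boundary values on $\partial B_1(p)$ with $\|f\|\leq2L$. There are submanifolds $\mathsf D_p(f)$ and $\mathsf N_p(f)$ with these boundary values, depending smoothly on $p$ and $f$, with the following properties.
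\begin{enumerate}
\item The disc $\mathsf D_p(f)$ is a minimal graph $(u_D,v_D)$ over $B_1(p)$.
\item The neck $\mathsf N_p(f)$ has a second boundary component, along which it meets $\{t=0\}$ orthogonally. It is a graph $(u,v)$ over $r\geq2$, and it is critical for the area under the constraint $\int\zeta u\,x\,dx=0$. For $r\leq5$ it is $\tO(\eps)$-close in $C^2$ to a half-catenoid of waist $a=1+o(1)$. For $r\geq4$,
\begin{equation}\label{eq:neck}
(u,v)=(u_D,v_D)+\big(c_a(r)-c_a(R),0\big)+\phi,\qquad\|\phi\|_{\mathcal X}=\tO(\eps).
\end{equation}
\item The areas satisfy
\begin{equation}\label{eq:cost}
|\mathsf N_p(f)|-|\mathsf D_p(f)|=W(p)+\overline{\Psi(z)}+\cR_0(z)+\cR_1(f).
\end{equation}
Here $|dW|\leq C\eps$, the functional $\cR_0$ is $O(\sqrt\mu L)$-small, and $\cR_1$ is $\tO(1/R)$-small, uniformly in $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
The error estimates below also hold for one derivative with respect to $f$, by differentiating the same expressions. Although a variation with $\|\dot f\|=1$ may have a large mean, it changes $a$ only by $O(\sqrt\mu)$ and the arguments $\tau u$, $\tau v$ of the metric only by $O(\eps)$.

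\smallskip
\noindent\textbf{Step 1: the disc.}
By Lemma~\ref{lem:graph}, the minimal surface system on $B_1(p)$ is a $\tO(1/R)$ perturbation of the Euclidean system $-\Delta z=\rho(p)$, $\Delta V=0$. Let $\hat f$ be the harmonic extension of $f$ to the unit ball. The contraction principle gives a solution
\[(z_D,V_D)(y)=\hat f(y)+\Big(\frac{\rho(p)}{2m}(1-|y|^2),0\Big)+\tO(1/R)\quad\text{in }C^{2,1/2}.\]
In the dilated coordinates, $(u_D,v_D)$ has first derivatives $\tO(\eps)$ and second derivatives $\tO(\tau)$. Set $a=a(z_D(0))$, so that $c_a(R)=u_D(0)$ and
\begin{equation}\label{eq:a}
a^{m-1}=\Psi'\big(\bar z+\tfrac{\rho(p)}{2m}\big)+\tO(\mu/R).
\end{equation}

\smallskip
\noindent\textbf{Step 2: the neck.}
Let $\chi(r)$ vanish for $r\leq3$ and equal $1$ for $r\geq4$. Translate $X_a$ by $v_D(0)$, and add $\chi\cdot(u_D-u_D(0),v_D-v_D(0))$ to its $(t,v)$ components. The resulting submanifold has boundary values $f$, and satisfies the constraint and the free boundary condition. Along it, the metric is Euclidean up to $\tO(\eps)$ and has derivatives $O(\tau)$. Its mean curvature is therefore $\tO(\eps)$ for $r\leq4$.

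For $r\geq4$, the Euler--Lagrange operator acting on $\mathbf u=(u,v)$ has the form
\[A_1(\tau x,\tau\mathbf u,\partial\mathbf u)\,\partial^2\mathbf u+\tau A_2(\tau x,\tau\mathbf u,\partial\mathbf u).\]
Subtract the equation of the disc and the Euclidean equation of the catenoid. Since $\partial c_a=O(r^{1-m})$ and $\partial^2c_a=O(r^{-m})$, what remains is $\tO(\tau^2+\tau r^{1-m}+\eps r^{-m})$, with the corresponding H\"older bounds. As $\tau r\leq\eps$, the error is $\tO(\eps)$ in $\mathcal Y$.

Now perturb by $\phi_0Z+\phi'$. The same formula shows that the linearized problem differs from $(\mathcal J_a,\mathcal N_a)$ by $\tO(\eps)$ in operator norm. It also shows that the second derivatives of the nonlinear operator are $\tO(1)$. Lemma~\ref{lem:linear} and the contraction principle give a solution of the constrained problem with $\|\phi\|_{\mathcal X}=\tO(\eps)$. It is locally unique, hence independent of the choice of frames, and it is smooth in $(p,f)$. This proves (1) and (2).

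\smallskip
\noindent\textbf{Step 3: comparison of integrals.}
Let $I(\tau x,\tau u,\tau v,\partial u,\partial v)$ be a fixed smooth function which is even in $\partial u$. On both submanifolds $\partial u=\tO(r^{1-m})$ for $r\geq4$. By \eqref{eq:neck},
\[|I(\mathsf N)-I(\mathsf D)|\leq C\tau\big(c_a(R)-c_a(r)\big)+\tO(\tau\eps)+\tO\big(r^{2-2m}+\eps/r\big).\]
The first two terms have integral $O(\tau R^2)=O(\theta)$, and the last has integral $\tO(1)$. Thus
\begin{equation}\label{eq:compare}
\int_{4\leq r\leq R}|I(\mathsf N)-I(\mathsf D)|\,dx=\tO(1).
\end{equation}
If $f=0$ and $I$ vanishes whenever its first three arguments do, the last term gains a factor $\tO(\tau r)$. In that case the integral \eqref{eq:compare} is $O(\theta)$.

Define $W(p)$ to be the left side of \eqref{eq:cost} at $f=0$. By criticality, its derivative in $p$ is obtained by differentiating only the metric $G_p$. Since $G_p(0)$ does not depend on $p$, the improved form of \eqref{eq:compare} applies, and the region $r\leq4$ contributes $\tO(\tau)$. Dividing by the unit $\omega\theta$, we find that $dW$ is bounded for the metric $g$. That is, $|dW|\leq C\eps$.

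\smallskip
\noindent\textbf{Step 4: the gradient.}
By criticality, the gradient $n=(n_0,n')$ of $|\mathsf N_p|-|\mathsf D_p|$ is the difference of the boundary momenta $\partial\mathcal L/\partial(\partial_r z,\partial_rV)$ of the neck and the disc on $\partial B_1(p)$, multiplied by the area density $\omega+O(\eps^2)$. We have $\omega Rc_a'(R)/\theta=a^{m-1}+O(R^{-2})$. Lemma~\ref{lem:graph} and \eqref{eq:neck} therefore give
\[n=(a^{m-1},0)+\tO(1/R)\quad\text{in }C^{1,1/2}.\]

The means satisfy better estimates. In the dilated coordinates, $\omega\bar n$ is the difference of the fluxes of $\mathsf N$ and $\mathsf D$ through $r=R$ in the directions $\partial_t$ and $\partial_v$. The derivatives of the area integrand in these directions have the form $\tau I$, with $I$ as in Step 3. Translation in $v$ preserves both the constraint and $\{t=0\}$, so the corresponding flux is the integral of this derivative. By \eqref{eq:compare},
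\[\bar n'=\tO(\tau)=\tO(\eps/R).\]
For the direction $\partial_t$, integrate the equation of the neck over $4\leq r\leq R$ and that of the disc over $r\leq R$. The flux of the neck through $r=4$ is $\omega a^{m-1}+\tO(\eps)$, so
\[\bar n_0=a^{m-1}+\tO(\eps)=a^{m-1}+\tO(\sqrt\mu/R).\]

Together with \eqref{eq:a}, these estimates show that \eqref{eq:cost} holds with $\cR_1$ as claimed and
\[\cR_0(z)=\Psi\big(\bar z+\tfrac{\rho(p)}{2m}\big)-\Psi\big(\tfrac{\rho(p)}{2m}\big)-\overline{\Psi(z)}.\]
The gradient of $\cR_0$ is $\Psi'(\bar z+\rho(p)/2m)-\Psi'(z)$. It is $O(\mu L)$ in $C^{1,1/2}$, and so is its derivative in $f$.
\end{proof}

From now on we regard $\cR_0$ and $\cR_1$ as functionals of $(w,V)$, where $w=\Psi(z)$, on the ball $\|(w,V)\|\leq L$. The substitution multiplies $n_0$ by $(\Psi^{-1})'(w)$, which is bounded and is constant up to $O(\mu L)$. It therefore preserves smallness up to a constant factor. The main term of \eqref{eq:cost} becomes simply $\bar w$.

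\subsection{Extension to rough boundary values}

Let $\mathcal T$ be the space $H^{1/2}(\s^{m-1})$ with the Hilbert norm
\[|f|_{\mathcal T}^2=\mu|\bar f_0|^2+\eps^2|\bar f'|^2+\int_{\B^m}|\nabla\hat f|^2.\]
The trace $f$ of $U=(w,V)$ on $\partial B_1(p)$ satisfies $|f|_{\mathcal T}\leq C\|DU\|_{L^2(B_1(p))}$.

We use the following extension theorem of Wells \cite{Wells}; see also \cite{ALM}. Let $\Phi$ be a function and $\mathbf G$ a vector field on a subset of a Hilbert space, and suppose that
\[|\mathbf G(x)-\mathbf G(y)|\leq\kappa|x-y|,\qquad|\Phi(y)-\Phi(x)-\langle\mathbf G(x),y-x\rangle|\leq\kappa|x-y|^2.\]
Then $\Phi$ extends to a $C^1$ function on the whole space whose gradient extends $\mathbf G$ and is $C\kappa$-Lipschitz, with $C$ an absolute constant.

\begin{lemma}\label{lem:ext}
A $\kappa$-small functional on $\{\|f\|\leq L\}$ extends, with its differential, to a $C^1$ function on $\mathcal T$. The extension, its gradient, and the Lipschitz constant of its gradient are bounded by $CL^2\kappa$.
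\end{lemma}

\begin{proof}
By the Schauder estimates for the Neumann problem, the gradient for the inner product of $\mathcal T$ has $C^1$ norm at most $C\kappa$ as a map from $\|\cdot\|$ to $\|\cdot\|$. Its derivative $S$ at any point is symmetric for this inner product. Following Lax \cite{Lax}, take a smooth $f$ with $|f|_{\mathcal T}=1$ and apply the Cauchy--Schwarz inequality repeatedly:
\[|Sf|_{\mathcal T}^{2^j}\leq|S^{2^j}f|_{\mathcal T}\leq C(C\kappa)^{2^j}\|f\|.\]
Letting $j\to\infty$ shows that $S$ has norm at most $C\kappa$ on $\mathcal T$. The ball $\{\|f\|\leq L\}$ is convex, so Wells' theorem applies. Multiply the extension by a radial cut-off at scale $CL$.
\end{proof}

For each $p$ we fix such extensions of $\cR_0$ and $\cR_1$. For $\cR_0$ we apply the lemma to scalar functions, so that its extension is still independent of $V$. No continuity in $p$ is required of the extensions.

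\section{The position of the holes}\label{sec:holes}

\subsection{An energy on all configurations}

Let $\nu_q$ be the probability measure on $\partial B_1(q)$ which is uniform in normal coordinates. Let $\cH$ be the space of pairs $U=(w,V)$ of class $H^1$ with $V$ orthogonal in $L^2$ to $\ker J$, with norm $\|DU\|_{L^2}$. Set
\[Q(U)=\int_M|dw|^2+\mu\rho w^2+|\nabla V|^2-\eps^2\langle\mathcal BV,V\rangle.\]
Multiply $e_0$ and $e_1$ by cut-offs in $Dw/L$ and $DU/L$ respectively, equal to $1$ on the unit ball.

Let $\bp=(p_1,\dots,p_N)\in M^N$, with repetitions allowed. Call $p_i$ \emph{isolated} if $d(p_i,p_j)>4$ for all $j\neq i$. Define
\begin{align*}
\cE_\bp(U)&=\tfrac12Q(U)-\int_M\rho w+\sum_{i=1}^N\big(\nu_{p_i}(w)+W(p_i)\big)+\cP_\bp(U),\\
\cP_\bp(U)&=\int_M(e_0+e_1)+\sum_{p_i\text{ isolated}}(\cR_0+\cR_1)\big(U|_{\partial B_1(p_i)}\big).
\end{align*}

We say that $(\bp,U)$ is \emph{geometric} if all the points are isolated, $U$ is continuous and of class $C^{2,1/2}$ up to the spheres $\partial B_1(p_i)$ from both sides, $\sup|DU|<L$, and the traces $f_i$ of $U$ on these spheres satisfy $\|f_i\|<L$. In that case, by Lemma~\ref{lem:graph} and Proposition~\ref{prop:neck}, $\cE_\bp(U)$ is, up to a fixed constant, the signed area of
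\begin{equation}\label{eq:Gamma}
\Gamma=\operatorname{graph}(U)+\sum_i\big(\mathsf N_{p_i}(f_i)-\mathsf D_{p_i}(f_i)\big).
\end{equation}

By a partition of unity, $\cP_\bp$ is a sum of $O(N)$ terms, each depending on the restriction of $U$ to a unit ball $B$. These balls have bounded overlap. With respect to the norm $\|DU\|_{L^2(B)}$, each term, its differential and the Lipschitz constant of its differential are $O(\kappa)$, where
\[\kappa=\mu^{1/3}+R^{-1/2}.\]
For the terms which involve $V$, the bound is $O(R^{-1/2})$. Note that $\kappa|\log\mu|\to0$.

\begin{lemma}\label{lem:crit}
For large $N$ and every $\bp$, the functional $\cE_\bp$ has a unique critical point $U_\bp\in\cH$. The critical value $F(\bp)$ is a bounded function on $M^N$, and
\begin{equation}\label{eq:quad}
|F(\bp)-\cE_\bp(U)|\leq C\|d\cE_\bp(U)\|_{\cH^*}^2\qquad\text{for all }U\in\cH.
\end{equation}
\end{lemma}

\begin{proof}
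The form $Q$ defines an isomorphism $\cH\to\cH^*$ with uniform bounds. For $w$ this follows from $\min\rho>0$. For $V$ it is, after rescaling, the invertibility of $J$ on the complement of its kernel. Since $d\cP_\bp$ is $C\kappa$-Lipschitz, $d\cE_\bp$ is a bi-Lipschitz bijection. All the claims follow.
\end{proof}

We record some standard bounds for Green functions. Let $G$ be the kernel of $P^{-1}$, where $P=-\Delta+\mu\rho$. Let $G'$ be the kernel of the inverse of $\nabla^*\nabla-\eps^2\mathcal B$ on the complement of $\ker J$. After rescaling, $P$ is the operator $-\Delta+\rho$ on the manifolds $(M,\mu\eps^{-2}g)$, which have uniformly bounded geometry. Similarly, $G'$ is the Green kernel of $J$ on $(M,g)$. Hence, for $d=d(x,y)\geq1$,
\begin{equation}\label{eq:green}
|D_xD_yG|\leq Cd^{-m}e^{-\sqrt\mu\,d/C},\qquad|D_xD_yG'|\leq Cd^{-m}.
\end{equation}
Moreover, writing $G_q=\nu_q(P^{-1}\nu_q)$,
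\begin{equation}\label{eq:self}
0\leq P^{-1}\nu_q\leq C|\log\mu|,\qquad G_q-G_p=o(1)\quad\text{if }d(p,q)\leq20.
\end{equation}
Indeed, at bounded distances $G$ converges to the Newtonian kernel if $m\geq3$. If $m=2$, the function $G+\frac1{2\pi}\log(\sqrt\mu\,d)$ is bounded and equicontinuous near the diagonal in the metric $\mu\eps^{-2}g$.

\subsection{Almost maximal configurations}

Call $\bp$ \emph{almost maximal} if $F(\bp)\geq\sup F-1/N$. The estimates below are uniform over such configurations.

\begin{lemma}\label{lem:exchange}
Let $\bp$ be almost maximal and $U_\bp=(w,V)$. For every $i$ and every $q\in M$,
\begin{equation}\label{eq:exchange}
(\nu_q-\nu_{p_i})\big(w+P^{-1}\nu_{p_i}\big)\leq\tfrac12(G_q-G_{p_i})+C\eps\,d(p_i,q)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\bp'$ be obtained by moving $p_i$ to $q$. Put $\varphi=P^{-1}(\nu_q-\nu_{p_i})$ and $U'=(w-\varphi,V)$. By \eqref{eq:self}, $\|D\varphi\|_{L^2}^2\leq C|\log\mu|$. Only boundedly many points become or cease to be isolated, so $\cP_{\bp'}-\cP_\bp$ and its differential are $O(\kappa)$. It follows that $\|d\cE_{\bp'}(U')\|_{\cH^*}=o(1)$. By \eqref{eq:quad} and a Taylor expansion of $\cE_\bp$ at its critical point,
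\[F(\bp')=F(\bp)+(\nu_q-\nu_{p_i})(w)-\tfrac12(\nu_q-\nu_{p_i})(\varphi)+W(q)-W(p_i)+o(1).\]
Now use $F(\bp')\leq F(\bp)+1/N$, the symmetry of $P^{-1}$, and $|dW|\leq C\eps$.
\end{proof}

\begin{proposition}\label{prop:apriori}
Suppose that $\delta$ is small and $N$ is large, and let $\bp$ be almost maximal. Then $d(p_i,p_j)>10$ for $i\neq j$. Moreover, $U_\bp$ is continuous, and $DU_\bp$ is bounded by $C|\log\mu|$ in $C^{1,1/2}$ on each side of the spheres $\partial B_1(p_i)$. In particular, $(\bp,U_\bp)$ is geometric.
\end{proposition}

\begin{proof}
Write $U=U_\bp=(w,V)$.

\smallskip
\noindent\textbf{Step 1: the effect of the remainder.}
Apply the Green operators to the local terms of $d\cP_\bp(U)$. Use \eqref{eq:green} for distant terms and the invertibility of $Q$ for nearby ones. On each unit ball $B$ we obtain
\begin{equation}\label{eq:V}
\|DV\|_{L^2(B)}\leq CR^{-1/2}|\log\eps|=o(1).
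\end{equation}
In the same way, $w=P^{-1}(\rho-\sum\nu_{p_i})+w_1$ with $\|Dw_1\|_{L^2(B)}\leq C\kappa|\log\mu|=o(1)$. Replace $w_1$ by a mollification at unit scale. This gives a Lipschitz function $\hat w$ with
\begin{equation}\label{eq:hat}
\|w-\hat w\|_{H^1(B)}=o(1),\qquad P\hat w=\rho-\sum_i\nu_{p_i}+o(1),
\end{equation}
where the last error is in $L^\infty$. In particular, \eqref{eq:exchange} holds for $\hat w$.

Test the equation for $w$ against the constant $1$, and recall that $\int\rho=N$. This gives $\mu|\int\rho w|\leq C\kappa\sqrt\mu N$. Hence
\begin{equation}\label{eq:mean}
\frac1N\int_M\rho\hat w=o(\mu^{-1/2}).
\end{equation}

\smallskip
\noindent\textbf{Step 2: the oscillation of $\hat w$.}
Let $w_+=\max\hat w$ and $y=w_+-\hat w\geq0$. The maximum principle gives $w_+\leq2/\mu$, and \eqref{eq:mean} gives $w_+\geq-1/\mu$. So $Py=\sum_j\nu_{p_j}+O(1)$.

On a ball $B_6(x)$, write $y$ as the sum of a nonnegative $P$-harmonic function, the Dirichlet Green potentials of the measures $\nu_{p_j}$, and a bounded term. If $p_j\in B_4(x)$, its potential is bounded above and below by positive constants on $B_2(x)$. Otherwise it is nonnegative and $P$-harmonic on $B_3(x)$. Harnack's inequality gives
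\begin{equation}\label{eq:harnack}
\sup_{B_2(x)}y+\#\{j:p_j\in B_4(x)\}\leq C\Big(1+\inf_{B_2(x)}y\Big).
\end{equation}

Choose $q$ with $y(q)=0$, so that $\nu_q(y)\leq C$. By \eqref{eq:exchange} and \eqref{eq:self}, $\nu_{p_i}(y)\leq C|\log\mu|$ for every $i$. By \eqref{eq:harnack}, $y\leq C|\log\mu|$ on all the spheres $\partial B_1(p_i)$.

The minimum of $\hat w$ is attained on one of these spheres. Otherwise, by \eqref{eq:mean}, we would have $-\Delta\hat w=\rho(1-\mu\hat w)+o(1)>0$ near a minimum point. Therefore
\begin{equation}\label{eq:osc}
\operatorname{osc}\hat w\leq C|\log\mu|,\qquad\sup|\hat w|=o(\mu^{-1/2}),\qquad\sup|d\hat w|\leq C|\log\mu|.
\end{equation}
The gradient bound follows from \eqref{eq:hat} and \eqref{eq:harnack}, since the potential of each $\nu_{p_j}$ is Lipschitz.

\smallskip
\noindent\textbf{Step 3: separation.}
In $\R^m$, let $\nu'$ be the average of the measures $\nu_q$ over $|q|=20$. Let $\psi$ be the compactly supported solution of $-\Delta\psi=\nu_0-\nu'$. By Newton's theorem, $\psi$ is nonnegative, vanishes outside $B_{21}$ and is positive on $\overline{B_{11}}$. It depends only on $m$. We choose $\delta$ so small that
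\begin{equation}\label{eq:delta}
\max\rho\int_{\R^m}\psi<\min_{\overline{B_{11}}}\psi.
\end{equation}

Suppose that $d(p_1,p_2)\leq10$, and let $y_1=\hat w+P^{-1}\nu_{p_1}$. Then $y_1$ is $C|\log\mu|$-Lipschitz and $\Delta y_1\geq\nu_{p_2}-\rho-o(1)$. The metric on $B_{21}(p_1)$ is Euclidean up to $O(\eps^2)$, so we may compute in $\R^m$ at the cost of an error $o(1)$. We get
\[\nu'(y_1)-\nu_0(y_1)=\int\psi\,\Delta y_1+o(1)\geq\min_{\overline{B_{11}}}\psi-\max\rho\int\psi-o(1).\]
By \eqref{eq:exchange} and \eqref{eq:self}, the left side is at most $o(1)$. This contradicts \eqref{eq:delta}.

\smallskip
\noindent\textbf{Step 4: regularity.}
There is a Lagrange multiplier $b\in\ker J$ such that
\begin{equation}\label{eq:EL}
d\cE_\bp(U)(\dot w,\dot V)=\int_M\langle b,\dot V\rangle\qquad\text{for all }(\dot w,\dot V)\in H^1.
\end{equation}
Testing against $(0,b)$ gives $\sup|b|=o(\eps)$. By \eqref{eq:V}, \eqref{eq:hat} and \eqref{eq:osc}, we have $\|DU\|_{L^2(B)}\leq C|\log\mu|$ on each unit ball.

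Away from the spheres, \eqref{eq:EL} is a smooth quasilinear system whose principal part is within $O(\kappa)$ of the Laplacian. Difference quotients give $H^2$ regularity. The Calder\'on--Zygmund inequality then gives $W^{2,s}$ bounds for a fixed $s>2m$, and the Schauder estimates apply. We obtain $\|DU\|_{C^{1,1/2}}\leq C|\log\mu|$ at distance at least $1/4$ from the spheres.

On $B_2(p_i)$, equation \eqref{eq:EL} is a transmission problem
\[\Delta U=(\nu_{p_i}-\rho,0)+\text{error}.\]
Consider continuous, piecewise $C^{2,1/2}$ functions which equal $U$ on $\partial B_2(p_i)$ and lie within $C|\log\mu|$, in this norm, of the mean of these boundary values. Their traces on $\partial B_1(p_i)$ satisfy $\|f\|<L$. On this set, Lemma~\ref{lem:graph} and Proposition~\ref{prop:neck} show that the error consists of a piecewise $C^{0,1/2}$ function and a $C^{1,1/2}$ density on $\partial B_1(p_i)$. Both have size $o(1)$ and Lipschitz constant $o(1)$.

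The contraction principle gives a piecewise $C^{2,1/2}$ solution with the required bound. It coincides with $U$, because $\cE_\bp$ is strictly convex on $U+H_0^1(B_2(p_i))$. Finally, $C|\log\mu|<L/2$ for large $N$, so $(\bp,U)$ is geometric.
\end{proof}

\section{Minimal excision of closed submanifolds}\label{sec:main}

We first show that $F$ attains its supremum, and that at a maximum point all the Lagrange multipliers vanish.

\begin{proposition}\label{prop:exact}
For large $N$, the function $F$ has a maximum point $\bp$. The union $\Sigma_N$ of the graph of $U_\bp$ over $M\setminus\bigcup B_1(p_i)$ and of the necks $\mathsf N_{p_i}(f_i)$ is a smooth free boundary minimal submanifold.
\end{proposition}

\begin{proof}
\textbf{Step 1: moving a point.}
Let $\bp$ be almost maximal and $U=U_\bp$. Move $p_i$ with unit velocity $e$, and call the resulting configuration $\bp^s$. Choose smooth bundle maps $\Phi_s$, with $\Phi_0$ the identity, which preserve $t$ and are the identity outside $B_2(p_i)$. We require that, over $B_{3/2}(p_i)$, they carry the coordinates of Section~\ref{sec:necks} at $p_i$ to those at $p_i^s$, with parallel transported frames. Let $U_s$ be obtained by transporting $U$ by $\Phi_s$ and subtracting its component in $\ker J$.

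For small $s$ the pair $(\bp^s,U_s)$ is geometric. The discs and necks depend smoothly on $p$, so $\cE_{\bp^s}(U_s)$ is differentiable in $s$ and $\|d\cE_{\bp^s}(U_s)\|_{\cH^*}=O(s)$. By \eqref{eq:quad},
\begin{equation}\label{eq:envelope}
F(\bp^s)=\cE_{\bp^s}(U_s)+O(s^2).
\end{equation}
The constants here may depend on $N$, but they are uniform over almost maximal configurations. Moving all the points at once, we get $|F(\bp')-F(\bp)|\leq C_Nd(\bp,\bp')$ for $\bp'$ in a neighbourhood of uniform size. A limit point of a maximizing sequence is therefore a maximum point. From now on, $\bp$ is such a point.

\smallskip
\noindent\textbf{Step 2: the first variation.}
We return to the variables $(z,V)$, for which \eqref{eq:EL} keeps its form, and put $\beta=\sup|b|$. Four graphs meet along $\partial B_1(p_i)$: the inner and outer parts of the graph of $U$, the neck, and the disc. They have the same boundary values. By \eqref{eq:EL}, their momenta $\pi=\partial\mathcal L/\partial(\partial_rz,\partial_rV)$ satisfy
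\begin{equation}\label{eq:momenta}
\pi_{\rm out}-\pi_{\rm neck}=\pi_{\rm in}-\pi_{\rm disc}=O(\beta).
\end{equation}
The last estimate is the Schauder estimate for the difference between the inner part and the disc, whose equations differ only by $b$. At fixed boundary values, $\mathcal L-\langle\pi,\partial_r(z,V)\rangle$ is a $CL$-Lipschitz function of $\pi$. Let $T_i$ be the sum of its values on the inner part and the neck, minus its values on the outer part and the disc. Then $|T_i|\leq CL\beta$.

Let $Y$ be a vector field near $M$ with $dt(Y)=0$. Let $Y^\top$ be its projection to $M$, and let $\dot V$ be the variation of $V$ obtained by moving the graph along $Y$. Integrate by parts on each piece of \eqref{eq:Gamma} and use \eqref{eq:momenta}. The first variation of the signed area is
\begin{equation}\label{eq:firstvar}
\delta\Gamma(Y)=\int_M\langle b,\dot V\rangle+\sum_i\Big(\int_{\partial B_1(p_i)}T_i\,\langle Y^\top,\partial_r\rangle+\Lambda_i(Y)\Big).
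\end{equation}
The last term comes from the constraint on the $i$-th neck. After absorbing a constant in its multiplier $\alpha_i$,
\[\Lambda_i(Y)=\int\zeta(r)\,\langle\alpha_i,x\rangle\,\langle Y^\top,\partial u\rangle\,dx.\]
On the support of $\zeta$ we have $\partial u=c'(r)x/r+o(1)$. Thus $|\Lambda_i(Y)|\leq C|\alpha_i|\sup|Y^\top|$. If $Y^\top=e+o(1)$ there, then
\[\Lambda_i(Y)=c_0\langle\alpha_i,e\rangle+o(|\alpha_i|)\]
with a fixed $c_0>0$.

\smallskip
\noindent\textbf{Step 3: the multipliers vanish.}
Take $Y=\partial_s\Phi_s|_{s=0}$. Since the discs and necks are critical, their dependence on $s$ in the moving coordinates contributes to first order only through their boundary values. The projection in the definition of $U_s$ is accounted for by \eqref{eq:EL}. Hence
\[\frac{d}{ds}\Big|_{s=0}\cE_{\bp^s}(U_s)=\delta\Gamma(Y)-\int_M\langle b,\dot V\rangle.\]
This derivative is zero, by maximality and \eqref{eq:envelope}. As $e$ is arbitrary, \eqref{eq:firstvar} gives
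\begin{equation}\label{eq:alpha}
|\alpha_i|\leq CL\beta\qquad\text{for all }i.
\end{equation}

Suppose that $\beta\neq0$. By hypothesis, $b/\beta$ is the normal part of a Killing field $K$ tangent to $\partial X$. We can take $K$ bounded in a fixed finite-dimensional space. It preserves $t$, and $\delta\Gamma(K)=0$. In our units,
\[|K^\top|\leq C/\eps,\qquad\dot V=\eta^{-1}\big(b/\beta+O(L\eps)\big).\]
Since $\ker J$ is finite-dimensional, $\int_M|b|^2\geq N\beta^2/C$. Then \eqref{eq:firstvar} and \eqref{eq:alpha} give
\[0\geq\frac{N\beta}{C\eta}-\frac{CLN\beta}{\eps}.\]
This is impossible for large $N$, because $\eta\asymp\eps^2$. So $b=0$, and all the $\alpha_i$ vanish.

The outer graph and the necks are therefore minimal. By \eqref{eq:momenta} they join in a $C^1$ way, hence smoothly. The necks meet $\partial X$ orthogonally and are smooth up to the boundary by elliptic regularity. They are embedded and lie over disjoint balls, and $t>0$ away from their waists by Proposition~\ref{prop:neck}. On the outer graph, $t=h(1+o(1))>0$.
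\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We now use the original metric $g$ and ordinary areas. Existence and the topological type are given by Proposition~\ref{prop:exact}. Part (2) follows from Propositions~\ref{prop:neck} and~\ref{prop:apriori}.

Over $\Omega_N=M\setminus\bigcup B(p_i,2\tau)$, the submanifold $\Sigma_N$ is a graph of bounded slope whose height tends to zero. Its slope tends to zero uniformly outside the balls $B(p_i,\sqrt R\,\tau)$, which have total volume $O(R^{-m/2})$. The rest of $\Sigma_N$ has area $O(N\tau^m)=o(1)$. This gives convergence in Hausdorff distance and as varifolds. For a smooth function $\varphi$, the first variation formula then yields
\begin{equation}\label{eq:bdrymeasure}
\int_{\partial\Sigma_N}\varphi=-\int_{\Sigma_N}\dv_{\Sigma_N}(\varphi\,\partial_t)\longrightarrow-\int_M\dv_M(\varphi\,\partial_t)=\int_M\varphi H.
\end{equation}
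This proves (1).

It remains to prove (3). Let $\partial_i$ be the boundary component near $p_i$. By (2) and \eqref{eq:bdrymeasure}, the functions
\[H_N=\sum_i\frac{|\partial_i|}{|B(p_i,\eps)|}\,\mathbf 1_{B(p_i,\eps)}\]
are uniformly bounded and converge weakly to $H$.

Given $\varphi\in H^1(\Sigma_N)$, regard it as a function on $\Omega_N$ and extend it harmonically into the holes. By scaling, the extension $\tilde\varphi$ satisfies $\int_M|d\tilde\varphi|^2\leq C\int_{\Sigma_N}|d\varphi|^2$. Let $\varphi_i$ be its mean on $\partial B(p_i,\eps)$. Each neck is uniformly quasi-isometric to $\tau\cC$, and $\int r^{1-m}\,ds=c(R)$ along a meridian of $\cC$. The Cauchy--Schwarz inequality for the spherical means, together with the trace inequality near the waist, gives
\[\sum_i\int_{\partial_i}|\varphi-\varphi_i|^2\leq C\tau c(R)\int_{\Sigma_N}|d\varphi|^2.\]
The Poincar\'e inequality gives
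\[\sum_i\int_{B(p_i,\eps)}H_N|\tilde\varphi-\varphi_i|^2\leq C\eps^2\int_{\Sigma_N}|d\varphi|^2.\]
Consequently,
\begin{equation}\label{eq:norms}
\Big|\,\|\varphi\|_{L^2(\partial\Sigma_N)}-\|\tilde\varphi\|_{L^2(M,H_N)}\Big|\leq o(1)\,\|d\varphi\|_{L^2(\Sigma_N)}.
\end{equation}

Pulling back the first $j+1$ eigenfunctions of $(M,H)$ to $\Sigma_N$ and using (1), we get $\limsup\sigma_j(\Sigma_N)\leq\lambda_j(M,H)$.

Conversely, take the first $j+1$ Steklov eigenfunctions of $\Sigma_N$, orthonormal on the boundary. By \eqref{eq:norms}, their extensions are bounded in $H^1(M)$. Along a subsequence they converge, weakly in $H^1$ and strongly in $L^2$, to functions which are orthonormal in $L^2(M,H)$. The metrics converge uniformly outside sets whose measure tends to zero, so the Dirichlet energy of each linear combination is lower semicontinuous. The min-max principle gives $\lambda_j(M,H)\leq\liminf\sigma_j(\Sigma_N)$.
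\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Here $H=m$, and the coordinates have Laplace eigenvalue $m$ on $M$. Theorem~\ref{thm:main} gives $\sigma_{d+1}(\Sigma_N)\to\lambda_{d+1}(M)/m>1$. For large $N$, the coordinates are $d$ linearly independent Steklov eigenfunctions of $\Sigma_N$ with eigenvalue $1$. They must therefore account for $\sigma_1,\dots,\sigma_d$. Finally, $|\Sigma_N|\to|M|$ and $|\partial\Sigma_N|\to m|M|$, which gives the limit of $\bar\sigma_1$.
\end{proof}

The last example shows that a Jacobi field which does not come from an isometry can be a real obstruction.

\begin{example}\label{ex}
Let $(M,g_M)$ be closed, of dimension $m\geq2$. Give $X=M\times\R\times[0,\infty)$ the metric
\[e^{-2te^s}g_M+ds^2+dt^2.\]
The submanifold $\{s=t=0\}$ is totally geodesic in $\partial X$ and has $H=m$. The field $\partial_s$ is tangent to $\partial X$, and its divergence along any $m$-plane is nonpositive. On a compact free boundary minimal submanifold of dimension $m$, this divergence would be negative at a maximum point of $t$, yet its integral would vanish. So $X$ contains no such submanifold.
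\end{example}

\end{document}
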